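\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Xb}{X_{\overline{\mathbb{Q}}}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{A Hecke Operator on Arithmetic Theta Series, Supersingular Cycles, and Selmer Groups of Even Orthogonal Motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Much of the theory of singular theta lifts rests on finding an operator which turns a complicated lift into a simpler one. The weight lowering operator kills holomorphic forms, and sends a harmonic form to its shadow. For Grassmannians of any dimension, \cite{Ze1} compares the weight changing operators on the two sides of the theta kernel, and in even dimension this relates the lifts of \cite{Ze2} to those of \cite{B1}. Behind these lifts lies the search for relations among algebraic cycles. Such relations are now known for special divisors \cite{B2}, for special cycles of any codimension \cite{BR}, for their extensions to integral models \cite{HM}, and for the Heegner cycles of \cite{Ze2} over modular curves \cite{Du}.

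We consider cycles which exist only in characteristic $p$. Let $X$ be an orthogonal Shimura variety over $\Q$ of even dimension $2d$, with integral model $\X$, and put $r=d+1$. If $p$ is inert in the discriminant field of the lattice, then the components $S$ of the supersingular locus modulo $p$ have the middle dimension $d$. They are the expected source of the Tate classes which appear on reducing $X$ (see \cite{XZ}). Beilinson's conjectures predict that they are torsion in $\CH^{r}(\X)$, that is, that they are boundaries of higher Chow cycles on $X$.

Our first goal is to construct these relations in every even dimension. The special cycles of codimension $r$ on $\X$ form a Siegel modular form $\Phi$ whose weight and genus both equal $r$. We show that the Hecke operator $T(p)$ acts on $\Phi$ as a lowering operator would. It kills the generic fiber, and the shadow that remains is
\[T(p)\Phi=\sum_{S}\theta_{S}\cdot[S],\]
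where $\theta_{S}$ is the theta series of a positive definite lattice attached to $S$ (Theorem \ref{shadow}). But $T(p)$ also kills every $\theta_{S}$, and it is diagonalizable. Hence \emph{both sides vanish} (Theorem \ref{main}). Every Fourier coefficient of the right hand side is thus the boundary at $p$ of an element of $\CH^{r}(X,1)_{\Q}$ which has no boundary at any other good prime.

Our second goal is an application to the Bloch--Kato conjecture. Let $\rho$ be the $2r$-dimensional Galois representation of a Hecke eigenfunction on a definite orthogonal group, and assume that its image is Zariski dense in $O_{2r}$. Assume also that the genus $r$ theta lift of the eigenfunction is non-zero, which by the Rallis inner product formula is essentially the condition $L(1,\rho)\neq0$. We prove that $H^{1}_{f}(\Q,\rho)=0$ if the local $L$-factors of $\rho$ at 2, at $\ell$, and at the bad primes have no pole at $s=0$. Without this last assumption we bound the Selmer group by local terms (Theorem \ref{selmer}).

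The model for both results is the work of Mildenhall \cite{Mi} and Flach \cite{Fl} on the square of a modular curve. Versions for Hilbert modular surfaces appear in \cite{La} and \cite{Wa}. These constructions use units on embedded curves, and we know of no earlier one in arbitrary dimension. Higher Chow cycles made of Borcherds products are studied over $\mathbb{C}$ in \cite{Ma}. In arbitrary rank, vanishing theorems for Selmer groups are known for adjoint representations \cite{NT} and at Rankin--Selberg central points \cite{LTXZZ}, while \cite{Sw} uses special cycles on Siegel threefolds at the central point. Our $\rho$ is of neither kind. The idea that arithmetic theta series behave like generalized Hecke eigenforms is suggested by the mock modular forms of weight one in \cite{DL}, which correspond to $d=0$. We do not treat split primes, or combinations of supersingular components that theta series fail to detect.

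There are 4 sections, and the technical proofs are collected in the last two. Section \ref{Operator} describes the cycles and evaluates $T(p)\Phi$. Section \ref{Cycles} contains the two main theorems. Sections \ref{ProofsT} and \ref{ProofsS} prove the auxiliary assertions of Sections \ref{Operator} and \ref{Cycles} respectively.

\section{The Operator $T(p)$ on Generating Series of Special Cycles \label{Operator}}

In this Section we set up the generating series and compute its image under $T(p)$. Proposition \ref{geom} and Lemmas \ref{hecke} and \ref{unimod} are proved in Section \ref{ProofsT}.

\medskip

Let $L$ be an even lattice of signature $(b,2)$, where $b=2d\geq2$ (the sign is opposite to that of \cite{Ze1}). Its rank is $2r$ with $r=d+1$. Put $V=L_{\Q}$ and $Q(x)=\frac{(x,x)}{2}$, and for $x\in V^{r}$ let $Q(x)$ be the matrix with entries $\frac{(x_{i},x_{j})}{2}$. The \emph{character} of $L$ is the quadratic character $\chi$ of discriminant $(-1)^{r}\det L$. Fix a finite set of primes $\Sigma$ containing the divisors of $2\det L$, and write $R=\Z[1/\Sigma]$ and $V_{\Sigma}=\prod_{q\in\Sigma}V_{\Q_{q}}$. A prime $p\notin\Sigma$ is \emph{inert} if $\chi(p)=-1$. This means that
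\begin{equation}
L/pL\text{ has no totally isotropic subspace of dimension }r. \label{nonsplit}
\end{equation}

Let $G=\mathrm{GSpin}(V)$, and let $K$ be a neat open subgroup of $G(\A_{f})\cap C(L\otimes\widehat{\Z})^{\times}$ that contains all the factors of this group outside $\Sigma$. Here $C$ is the Clifford algebra. The Shimura variety $X$ of level $K$ has a smooth canonical model $\X$ over $R$, carrying the Kuga--Satake abelian scheme \cite{MP1}. For a geometric point $s$ of $\X$, let $V(s)$ be the $R$-module of special quasi-endomorphisms which are integral outside $\Sigma$. It is positive definite, and the level structure embeds it into $V_{\Sigma}$, up to the action of $K$. If $q\notin\Sigma$ is not the characteristic of $s$, then $V(s)\otimes\Z_{q}$ embeds as a direct summand of $L\otimes\Z_{q}$.

For a symmetric $r\times r$ matrix $T$, let $\cZ(T)$ be the scheme of pairs $(s,x)$ such that $x\in V(s)^{r}$, $Q(x)=T$, and the entries of $x$ lie in the dual lattice $L^{*}$ at the primes of $\Sigma$. It is finite and unramified over $\X$. A function $\varphi$ on $(L^{*}/L)^{r}$ will be viewed as a Schwartz function on $V_{\Sigma}^{r}$, and thus as a locally constant function on $\cZ(T)$. We write $\mathbf{e}(T\tau)$ for $e^{2\pi i\,\mathrm{tr}(T\tau)}$. The main result of \cite{HM}, pulled back to level $K$, is the following

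\begin{thm}[Howard--Madapusi]
There are classes $C(T,\varphi)\in\CH^{r}(\X)_{\mathbb{C}}$, linear in $\varphi$, with the following properties. $(i)$ If $T>0$ and $\cZ(T)$ has pure codimension $r$, then $C(T,\varphi)$ is the push-forward of the fundamental cycle of $\cZ(T)$, weighted by $\varphi$. $(ii)$ The series $\Phi_{\varphi}=\sum_{T\geq0}C(T,\varphi)\mathbf{e}(T\tau)$ are the components of a holomorphic Siegel modular form of genus $r$ and weight $\frac{b}{2}+1=r$ for the Weil representation of $L$. \label{HM}
\end{thm}

Assertions about series with values in a Chow group are meant after applying an arbitrary linear functional. The geometric information we need is given in

\begin{prop}
$(i)$ For $T>0$ the scheme $\cZ(T)$ has pure codimension $r$. Each of its vertical components maps onto a $d$-dimensional component of a supersingular locus.

$(ii)$ Let $p$ be inert. Every irreducible component $S$ of the supersingular locus of $\X_{\F_{p}}$ is proper of dimension $d$. Let $M_{S}$ be the module $V(s)$ at a geometric generic point $s$ of $S$. Then $(M_{S},Q/p)$ is a positive definite unimodular $R$-lattice of rank $2r$ and character $\chi$.

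$(iii)$ If $x\in M_{S}^{r}$ defines a point of $\cZ(pT)$ and $\det T$ is a $p$-adic unit, then $\cZ(pT)$ is reduced at that point. \label{geom}
\end{prop}

Part $(ii)$ attaches to $S$ the classical theta series of weight $r$
\[\theta_{S,\varphi}(\tau)=\sum_{x\in M_{S}^{r}}\varphi(x)\,\mathbf{e}\big(p^{-1}Q(x)\tau\big).\]
Choose $N\geq3$, divisible by the level of $L$ and only by primes of $\Sigma$. Then $\Phi_{\varphi}$ and $\theta_{S,\varphi}$ lie in the space $M_{r}(\Gamma(N))$ of holomorphic forms of genus $r$ and weight $r$. Let $T(p)$ be the usual Hecke operator on this space, defined by the integral matrices of similitude $p$ which are congruent to $\mathrm{diag}(1_{r},p1_{r})$ modulo $N$.

For each subspace of $p^{-1}\Z^{r}/\Z^{r}\cong\F_{p}^{r}$, of dimension $j$, choose an integral matrix $A$ of determinant $p^{j}$ such that the subspace is $A^{-1}\Z^{r}/\Z^{r}$. Put $\mu(A)=(-1)^{j}p^{j(j-1)/2}$. This is the M\"{o}bius function of the poset of subspaces. Hence if $x$ is an $r$-tuple in a $\Z_{p}$-lattice $\Lambda$ then
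\begin{equation}
\sum_{A:\ xA^{-1}\in\Lambda^{r}}\mu(A)=\begin{cases}1&\text{if the entries of }x\text{ are independent in }\Lambda/p\Lambda,\\0&\text{otherwise.}\end{cases} \label{mobius}
\end{equation}

\begin{lem}
Let $p$ be inert. $(i)$ Let $F_{\varphi}=\sum_{T}a(T,\varphi)\mathbf{e}(T\tau)$ be either $\Phi_{\varphi}$ or $\theta_{S,\varphi}$, and put $\varphi_{A}(y)=\varphi(yA)$. For $p$-integral $T$, the $T$th coefficient of $T(p)F_{\varphi}$ is
\[\sum_{A}\mu(A)\,a\big(p\,{}^{t}\!A^{-1}TA^{-1},\varphi_{A}\big).\]
$(ii)$ $T(p)\theta_{S,\varphi}=0$. $(iii)$ $T(p)$ is diagonalizable on $M_{r}(\Gamma(N))$. \label{hecke}
\end{lem}

The multiplicities of $\cZ(pT)$ for general $T$ are complicated. The next lemma lets us avoid them.

\begin{lem}
Let $p\nmid2N$. An element of $M_{r}(\Gamma(N))$ is zero if its $T$th coefficient vanishes whenever $\det T$ is a $p$-adic unit. \label{unimod}
\end{lem}

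\begin{thm}
For every inert prime $p$ and every $\varphi$ we have
\[T(p)\Phi_{\varphi}=\sum_{S}\theta_{S,\varphi}\cdot[S],\]
the sum being over the components of the supersingular locus of $\X_{\F_{p}}$. \label{shadow}
\end{thm}

\begin{proof}
By Lemma \ref{unimod} it suffices to compare the coefficients at $T>0$ with $\det T$ a $p$-adic unit. Let $\cZ_{A}\subseteq\cZ(pT)$ be the closed subscheme on which $y=xA^{-1}$ is integral at $p$. The map $x\mapsto y$ identifies it with $\cZ(p\,{}^{t}\!A^{-1}TA^{-1})$, and $\varphi(x)=\varphi_{A}(y)$. By Lemma \ref{hecke}$(i)$, Proposition \ref{geom}$(i)$, and Theorem \ref{HM}$(i)$, the coefficient on the left is the push-forward of the cycle
\begin{equation}
\varphi\cdot\sum_{A}\mu(A)[\cZ_{A}]. \label{cycle}
\end{equation}
Over $R[1/p]$, integrality at $p$ can be read from the $p$-adic realization, so that each $\cZ_{A}$ is open and closed there. As $Q(x)\equiv0$ modulo $p$, Equation \eqref{nonsplit} shows that the entries of $x$ are never independent in $L/pL$. By Equation \eqref{mobius} the cycle \eqref{cycle} vanishes over $R[1/p]$.

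It is therefore a combination of components lying over the various $S$. Those of $\cZ_{A}$ come from tuples $y\in M_{S}^{r}$, for which $\det Q(y)$ is divisible by $p^{r}$. But $\det Q(y)=p^{r}\det T/(\det A)^{2}$, so that only $\det A=1$ contributes. By Proposition \ref{geom}$(iii)$ the multiplicity of $[S]$ is the sum of $\varphi(x)$ over $x\in M_{S}^{r}$ with $Q(x)=pT$. This proves the theorem.
\end{proof}

\section{Higher Chow Cycles and Selmer Groups \label{Cycles}}

An element of $\CH^{r}(X,1)$ is represented by a sum $\sum_{i}(Z_{i},g_{i})$, where $Z_{i}\subseteq X$ has codimension $d$, $g_{i}$ is a rational function on $Z_{i}$, and $\sum_{i}\mathrm{div}\,g_{i}=0$. For $q\notin\Sigma$, its \emph{boundary} $\partial_{q}\in\CH^{d}(\X_{\F_{q}})$ is the part over $q$ of the sum of the divisors of the $g_{i}$ on the closures of the $Z_{i}$.

\begin{thm}
For every inert prime $p$ and every $\varphi$ we have
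\[\sum_{S}\theta_{S,\varphi}\cdot[S]=0\qquad\text{with coefficients in }\CH^{r}(\X)_{\mathbb{C}}.\]
If $\varphi$ is rational and the cycle $Y$ is a Fourier coefficient of $\sum_{S}\theta_{S,\varphi}\cdot S$, then there is $\xi\in\CH^{r}(X,1)_{\Q}$ with $\partial_{p}\xi=Y$ and $\partial_{q}\xi=0$ for every $q\notin\Sigma\cup\{p\}$. \label{main}
\end{thm}

\begin{proof}
Theorem \ref{shadow} and Lemma \ref{hecke}$(ii)$ give $T(p)^{2}\Phi_{\varphi}=0$. By Lemma \ref{hecke}$(iii)$ we get $T(p)\Phi_{\varphi}=0$, which is the first assertion. A multiple of $Y$ is thus a sum of divisors of functions on integral subschemes of codimension $d$ in $\X$. The vertical subschemes only contribute rational equivalences inside the fibers, and the horizontal ones define the same multiple of $\xi$. This proves the theorem.
\end{proof}

By linear algebra, the theorem can be restated as follows.

\begin{cor}
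A cycle $\sum_{S}y_{S}S$ is torsion in $\CH^{r}(\X)$ provided that $\sum_{S}y_{S}a_{S}=0$ for every vector $(a_{S})$ satisfying $\sum_{S}a_{S}\theta_{S,\varphi}=0$ for all $\varphi$.
\end{cor}

The vectors $(a_{S})$ here form the kernel of the theta lift from a definite orthogonal group in $2r$ variables to $Sp_{2r}$. Apart from local sign conditions, this kernel is governed by the vanishing of the standard $L$-function at the edge point $s=1$ (see \cite{Ya}). We shall not use this description.

\medskip

We turn to Galois representations. Let $M_{0}$ be a positive definite even lattice of rank $2r\geq4$, spanning the space $(V',Q')$, and let $\Sigma$ contain the divisors of $2\det M_{0}$. Let $f$ be a locally constant function on
\[O(V')\backslash O(V'_{\A_{f}})\Big/\prod_{q\notin\Sigma}O(M_{0}\otimes\Z_{q})\]
which is an eigenfunction of the Hecke operators outside $\Sigma$. Extend a Schwartz function $\varphi$ on $(V'_{\Sigma})^{r}$ by the characteristic functions of $(M_{0}\otimes\Z_{q})^{r}$, and define the theta lift
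\[\theta(f,\varphi)=\int_{O(V')\backslash O(V'_{\A_{f}})}f(h)\sum_{x\in(V')^{r}}\varphi(h^{-1}x)\mathbf{e}\big(Q'(x)\tau\big)\,dh.\]
Fix a prime $\ell$ and an isomorphism $\mathbb{C}\cong\Ql$, and put $\Gamma_{\Q}=\mathrm{Gal}(\overline{\Q}/\Q)$. A continuous representation $\rho:\Gamma_{\Q}\to O_{2r}(\Ql)$ is \emph{attached to $f$} if, for all $q\notin\Sigma\cup\{\ell\}$, it is unramified at $q$ and the eigenvalues of $\rho(\mathrm{Frob}_{q})$ are the Satake parameters of $f$ in the standard representation. For an inert prime these have the form $1,-1,\alpha_{1}^{\pm1},\ldots,\alpha_{d}^{\pm1}$. In particular, $\det\rho$ is the character of $M_{0}$. We use the notation $H^{1}_{e}\subseteq H^{1}_{f}\subseteq H^{1}_{g}$ of \cite{BK}.

\begin{thm}
Assume that $\rho$ is attached to $f$ and has Zariski dense image in $O_{2r}$, and that $\theta(f,\varphi)\neq0$ for some $\varphi$.

$(i)$ For a set of primes $p$ of positive density there is a class $c_{p}\in H^{1}(\Q,\rho(1))$, arising from higher Chow cycles, which is ramified at $p$, is unramified outside $\Sigma\cup\{p,\ell\}$, and lies in $H^{1}_{g}$ at $\ell$.

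$(ii)$ The localization map
\[H^{1}_{f}(\Q,\rho)\to\frac{H^{1}_{f}(\Q_{\ell},\rho)}{H^{1}_{e}(\Q_{\ell},\rho)}\oplus\bigoplus_{q\in\Sigma,\ q\neq\ell}H^{1}_{f}(\Q_{q},\rho)\]
is injective. In particular, $H^{1}_{f}(\Q,\rho)=0$ if 1 is not an eigenvalue of Frobenius on $D_{\mathrm{cris}}(\rho)$ and $H^{0}(\Q_{q},\rho)=0$ for all $q\in\Sigma\setminus\{\ell\}$. \label{selmer}
\end{thm}

We first choose, for each inert $p\neq\ell$, a Shimura variety to which Theorem \ref{main} will be applied. Scaling by $p$ changes the Hasse invariant of $V'_{\Q_{p}}$. Hence there is a rational space $V$ of signature $(b,2)$ which is isometric to $(V',Q')$ at $p$ and to $(V',pQ')$ at all the other primes. It has self-dual lattices outside $\Sigma$, and the space of special quasi-endomorphisms of a supersingular point modulo $p$ is $(V',pQ')$.

Translating $f$ and $\varphi$ by an element of $O(V'_{\Sigma})$, we may assume that the integral defining $\theta(f,\varphi)$ remains non-zero when $O$ is replaced by $SO$. A supersingular base point with infinite level structure away from $p$ identifies $V'_{\Sigma}$ with $V_{\Sigma}$. Choose $L\subset V$, self-dual outside $\Sigma$, and then $K$, so small at $\Sigma$ that $\varphi$ is a function on $(L^{*}/L)^{r}$ and $f$ is invariant under the $\Sigma$-part of $K$.

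The uniformization of \cite{HP}, recalled in Section \ref{ProofsT}, identifies the set of components $S$ of the supersingular locus over $\overline{\F}_{p}$ with a finite union of adelic double quotients of $\mathrm{GSpin}(V')$. Each $S$ thus has a class $h_{S}$ in the double quotient of $SO(V')$, and $(M_{S},Q/p)$ is the lattice $h_{S}M_{0}\otimes R$ with its level structure. Summation over $S$ is a positive multiple of integration over $SO(V')\backslash SO(V'_{\A_{f}})$. Therefore some Fourier coefficient $Y=\sum_{S}y_{S}S$ of the series in Theorem \ref{main} satisfies
\begin{equation}
\sum_{S}y_{S}f(h_{S})\neq0. \label{nonzero}
\end{equation}
We shall test $Y$ against the cycle $S_{f}=\sum_{S}f(h_{S})S$. The next two assertions are proved in Section \ref{ProofsS}. The first is a coarse form of the intersection computations of \cite{XZ}, and the second is of the kind studied in \cite{Ne}.

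\begin{prop}
There is a Laurent polynomial $P(u;\alpha_{1},\ldots,\alpha_{d})$ over $\Q$, depending only on $d$, such that the intersection numbers on $\X_{\overline{\F}_{p}}$ satisfy
\[S\cdot S_{f}=P(p;\alpha_{1},\ldots,\alpha_{d})f(h_{S}).\]
It is invariant under permuting and inverting the $\alpha_{i}$, and the coefficient of $\alpha_{1}\cdots\alpha_{d}$ in it is a power of $u$. \label{inter}
\end{prop}

For example, $P=u(\alpha_{1}+\alpha_{1}^{-1}-2)$ when $d=1$.

\begin{lem}
Let $\rho$ have Zariski dense image in $O_{2r}$, and let $B$ be a finite-dimensional continuous representation of $\Gamma_{\Q}$ over $\Ql$. If every $g\in\Gamma_{\Q}$ acts on $B$ as a root of the characteristic polynomial of $\rho(g)$, then $B$ is a direct sum of copies of $\rho$. \label{isot}
\end{lem}

We shall also use the following three known results.
\begin{enumerate}
\item[(a)] For $q\notin\Sigma$, the model $\X_{\Z_{q}}$ has a smooth compactification whose boundary is a relative normal crossings divisor \cite{MP2}. For $q\neq\ell$ the $\ell$-adic cohomology of $\Xb$, with or without supports, is therefore unramified at $q$ and equal to that of $\X_{\overline{\F}_{q}}$.
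\item[(b)] For such $q$, the Frobenius on $H^{i}_{c}(\Xb,\Ql(d))$ is a root of the Hecke polynomial of the standard representation. This is the Eichler--Shimura relation for Shimura varieties of Hodge type (\cite{Wu}, see also \cite{Le}).
\item[(c)] The $\ell$-adic regulator of a geometrically trivial $K$-theory class on a variety over $\Q_{\ell}$ lies in $H^{1}_{g}$ (\cite{NN}, Theorem B).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{selmer}]
Let $\kappa$ be the $\ell$-adic cyclotomic character. Let $U$ be the set of $g\in\Gamma_{\Q}$ such that $\det\rho(g)=-1$, the eigenvalue 1 of $\rho(g)$ is simple, and $P$ is non-zero at $\kappa(g)$ and the eigenvalues $\alpha_{i}$ of $\rho(g)$. This set is open and stable under conjugation. It is non-empty: on a coset of the commutator subgroup $\kappa$ is constant and $\rho$ has Zariski dense image in a component of $O_{2r}$, while $P(u;\cdot)$ is a non-zero polynomial for every $u\neq0$. We prove $(i)$ for all $p\notin\Sigma\cup\{\ell\}$ whose arithmetic Frobenius lies in $U$.

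Take $X$, $Y$, and $S_{f}$ as above. Proposition \ref{inter} and Equation \eqref{nonzero} give $Y\cdot S_{f}\neq0$. Let $\mathbb{T}$ be the algebra generated by the coefficients of the Hecke polynomials at the primes outside $\Sigma\cup\{p,\ell\}$. Let $B^{i}\subseteq H^{i}_{c}(\Xb,\Ql(d))$ be the subspace on which $\mathbb{T}$ acts as it does on $f$. By (b), Chebotarev's theorem, and Lemma \ref{isot}, each $B^{i}$ is a sum of copies of $\rho$.

The uniformization is Hecke equivariant away from $p$, so that the class of $S_{f}$ lies in $B^{b}$. It pairs non-trivially with the proper cycle $Y$, hence has non-zero image in $H^{b}(\Xb,\Ql(d))$. Thus $\rho$ occurs in the interior cohomology, and is pure of weight 0. The weights of $H^{b-1}_{c}(\Xb,\Ql(d))$ are negative, so that $B^{b-1}=0$. It follows that some $t\in\mathbb{T}$ kills $H^{b-1}_{c}$ and has the eigenvalue 1 on $f$. The same argument allows us to choose $t$ away from any given finite set of primes.

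Let $\xi$ be given by Theorem \ref{main} for $Y$, extended linearly in $\varphi$. The transpose $t^{*}$ kills $H^{b+1}(\Xb,\Ql(r))$, by Poincar\'{e} duality. Hence $t^{*}\xi$ has a regulator in $H^{1}\big(\Q,H^{b}(\Xb,\Ql(r))\big)$. Let $c$ be its image in $H^{1}\big(\Q,(B^{b})^{\vee}(1)\big)$. Comparing two choices of $t$ with their product shows that $c$ is independent of $t$.

Given $q\notin\Sigma\cup\{\ell\}$, choose $t$ away from $q$. By (a), and since cycle classes are compatible with localization sequences, the restriction of $c$ to the inertia group at $q$ is given, up to sign, by the functional on $B^{b}$ of intersection with $\partial_{q}\xi$. This functional is zero for $q\neq p$. For $q=p$ it is non-zero on $S_{f}$. A suitable projection $(B^{b})^{\vee}\to\rho$ now takes $c$ to a class $c_{p}$ which is ramified at $p$, and (c) gives the condition at $\ell$. This proves $(i)$.

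Now let the cocycle $s$ represent an element of the kernel in $(ii)$. The local Tate pairings of $s$ with $c_{p}$ add up to zero. They vanish at $q\in\Sigma\setminus\{\ell\}$, where $s$ is trivial. They vanish at $\ell$, since $H^{1}_{e}$ is orthogonal to $H^{1}_{g}$. They also vanish at the remaining $q\neq p$, where both classes are unramified. Hence the pairing at $p$ is zero too. Up to sign, it is the product of $s(\mathrm{Frob}_{p})$ with the residue of $c_{p}$, which spans the line fixed by $\rho(\mathrm{Frob}_{p})$. By Chebotarev's theorem and continuity we deduce that
\[s(g)\perp\ker\big(\rho(g)-1\big)\qquad\text{for all }g\in U.\]

Let $\Delta$ be the kernel of $\rho\oplus\kappa$, and fix $g\in U$. For $h\in\Delta$ we have $hg\in U$ and $s(hg)=s(h)+s(g)$. Thus $s(\Delta)$ is orthogonal to a line. Its span is a subrepresentation of the irreducible $\rho$, so that $s(\Delta)=0$ and $s$ comes from $H^{1}(\Gamma_{\Q}/\Delta,\rho)$. By Lazard's theorem this group embeds into the first cohomology of the Lie algebra of $\Gamma_{\Q}/\Delta$. That Lie algebra is reductive, since it acts faithfully and semi-simply on $\rho\oplus\kappa$, and $\rho$ is a semi-simple module without invariants. The cohomology therefore vanishes, and $s$ is a coboundary.

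The last assertion follows since the summands in the target have the dimensions of the fixed space of Frobenius on $D_{\mathrm{cris}}(\rho)$ and of $H^{0}(\Q_{q},\rho)$ respectively. This completes the proof of the theorem.
\end{proof}

\section{Proofs of the Properties of $\cZ(T)$ and $T(p)$ \label{ProofsT}}

We recall the deformation theory from Section 5 of \cite{MP1}. Let $s$ be a point of $\X$ over an algebraically closed field $k$ of characteristic $q\notin\Sigma$, with Witt ring $W$. Its crystalline realization is a self-dual $W$-lattice $\mathbf{H}$ of rank $2r$ containing $V(s)$. The Hodge filtration is an isotropic line $\omega\subset\mathbf{H}/q\mathbf{H}$, orthogonal to $V(s)$. Put $E=\omega^{\perp}/\omega$. Lifts of $s$ to $k[\epsilon]$ or to $W/q^{2}$ correspond to isotropic lifts of $\omega$, and a special endomorphism lifts if and only if it is orthogonal to the lifted line. The locus to which it deforms is defined by one equation. In particular, if some special endomorphisms span the subspace $I$ of $E$, then their locus in the special fiber has the tangent space
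\begin{equation}
\Hom(\omega,I^{\perp})\subseteq\Hom(\omega,E). \label{tangent}
\end{equation}

We also need the results of Sections 5--7 of \cite{HP}. The supersingular locus has dimension $d-1$ if $\chi(q)=1$. For inert $p$ and $k=\overline{\F}_{p}$, the completion of $\X_{W}$ along it is
\[\mathrm{GSpin}(V^{(p)})\big\backslash\big(\mathrm{RZ}\times G(\A_{f}^{p})/K^{p}\big).\]
Here $\mathrm{RZ}$ is the Rapoport--Zink space, and $V^{(p)}$ is the positive definite space which has the discriminant of $V$ and agrees with $V$ at all the primes except $p$. The $k$-points of $p^{\Z}\backslash\mathrm{RZ}$ are the self-dual lattices $\mathbf{L}\subset V^{(p)}\otimes W[1/p]$ for which $(\mathbf{L}+\Fr\mathbf{L})/\mathbf{L}$ has length 1, where $\Fr$ acts through $W$. At such a point $\mathbf{H}=\Fr\mathbf{L}$, the line $\omega$ is the image of $p\mathbf{L}$, and $x\in V^{(p)}$ is integral at $p$ if and only if $x\in\mathbf{L}$.

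For a $\Z_{p}$-lattice $M\subset V^{(p)}_{\Q_{p}}$ which is self-dual for $Q/p$, put $\Omega=M/pM$, with the non-split form $Q/p$. The map $\mathbf{L}\mapsto\cL=p\mathbf{L}/pM_{W}$ identifies the reduced locus $D_{M}$ defined by $M\subset\mathbf{L}$ with the variety
\[\big\{\cL\subset\Omega_{k}\text{ Lagrangian}\ \big|\ \dim(\cL\cap\Fr\cL)=d\big\}.\]
This variety is smooth and projective of dimension $d$. It has two connected components, one in each family of Lagrangians. As $M$ varies these are exactly the irreducible components of the reduced scheme of $p^{\Z}\backslash\mathrm{RZ}$.

Put $\cN=\cL\cap\Fr\cL$. The description of $\mathbf{H}$ and $\omega$ shows that the kernel of $\Omega_{k}\to\mathbf{H}/p\mathbf{H}$ is $\Fr\cL$. If $I_{M}$ denotes the span of $M$ in $E$, we get
\begin{equation}
\omega=(\cL+\Fr\cL)/\Fr\cL\cong\cL/\cN,\qquad I_{M}=\Omega_{k}/(\cL+\Fr\cL)\cong\cN^{\vee}. \label{bundles}
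\end{equation}
These equalities hold at every point and concern subquotients of a trivial bundle on a reduced scheme. They are therefore equalities of vector bundles.

\begin{proof}[Proof of Proposition \ref{geom}]
$(i)$ The scheme $\cZ(T)$ is locally defined by $r$ equations, so that its components have dimension at least $b+1-r=d$. The generic fiber has codimension $r$, and the supersingular loci have dimension at most $d$. It thus suffices to show that a component of $\cZ(T)_{\F_{q}}$ whose geometric generic point $s$ is not supersingular has dimension at most $d-1$.

The Hodge slopes of $\mathbf{H}$ are $-1,0,\ldots,0,1$, and its negative Newton slopes add up to $-1$. By the Newton--Hodge decomposition \cite{Ka}, the part of slope 0 is a direct summand $\mathbf{H}_{0}$ which is spanned by its Frobenius invariants, and $\mathbf{H}_{0}/q\mathbf{H}_{0}$ injects into $E$. The module $V(s)\otimes\Z_{q}$ is saturated in these invariants, and has rank at least $r$. Hence there is $y\in V(s)^{r}$ whose entries are independent in $E$. Multiplying by a unit of $R$, we may assume that $(s,y)$ is a point of $\cZ(Q(y))_{\F_{q}}$. By Equation \eqref{tangent} the tangent space there has dimension $b-r=d-1$. This bounds the dimension of the closure of $s$.

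$(ii)$ The points of $D_{M}$ at which $\cL$ contains a non-zero vector of $\Omega$ form finitely many varieties of the same type, of dimension $d-1$. Call the other points \emph{general}. At a general point $\mathbf{L}\cap V^{(p)}_{\Q_{p}}=M$. Thus $M_{S}$ is an $R$-lattice in $V^{(p)}$ which equals some $M$ at $p$ and is self-dual at the other primes outside $\Sigma$. As scaling does not change the character in even rank, $(ii)$ follows.

$(iii)$ The entries of $x$ span an $r$-dimensional subspace $J$ of $\Omega$. We claim that $J_{k}\cap\cL=0$ at a general point. Each step in the chain $\cL\supseteq\cL\cap\Fr^{-1}\cL\supseteq\ldots$ lowers the dimension by at most 1. Hence there is $v\neq0$ with $v,\Fr v,\ldots,\Fr^{d}v\in\cL$. If these vectors were dependent, they would span a non-zero subspace of $\cL$ defined over $\F_{p}$. So they form a basis of $\cL$. The vectors $\Fr^{i}v$, $i\geq0$, span $\Omega_{k}$, since the orthogonal complement of their span is a rational subspace of $\cL$. They therefore span the $r$-dimensional space $(\Omega/J)_{k}$, which forces the first $r$ of them to be independent there. This proves the claim, and applying $\Fr$ gives $J_{k}\cap\Fr\cL=0$ as well.

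It follows from Equation \eqref{bundles} that $x$ spans $I_{M}$, which has dimension $d$. Using Equation \eqref{tangent} we can eliminate $d$ of the $b$ coordinates with $d$ of the $r$ equations. The completed local ring of $\cZ(pT)_{W}$ at our point becomes $W[[t_{1},\ldots,t_{d}]]/(g)$. Since its special fiber has dimension $d$, we have $p\mid g$. It remains to show that $g/p$ is a unit.

If it is not, then the point lifts to $W/p^{2}$ together with $x$. The lifted line has a generator $y+pw$, where $w\in\mathbf{H}$ and $y\in\sum_{i}Wx_{i}$ has a non-zero image $\overline{y}\in J_{k}\cap(\cL+\Fr\cL)$. This generator is isotropic and orthogonal to $y$, so that
\[Q(y)+p(y,w)\equiv2Q(y)+p(y,w)\equiv0\pmod{p^{2}}.\]
Hence $\overline{y}$ is isotropic for $Q/p$. But $(\cL+\Fr\cL)/\cN$ is a hyperbolic plane, so that $\overline{y}$ lies in $\cL$ or in $\Fr\cL$. This contradicts the claim, and proves the proposition.
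\end{proof}

\begin{proof}[Proof of Lemma \ref{hecke}]
$(i)$ The cosets defining $T(p)$ have the representatives
\[\gamma_{A}\begin{pmatrix}A&B\\0&D\end{pmatrix},\qquad D=p\,{}^{t}\!A^{-1},\quad B\equiv0\ (\mathrm{mod}\ N),\]
where $\gamma_{A}\in Sp_{2r}(\Z)$ is congruent to $\mathrm{diag}(A^{-1},{}^{t}\!A)$ modulo $N$. In weight $r$,
\[T(p)F=p^{r^{2}-r(r+1)/2}\sum_{A,B}(\det D)^{-r}(F|\gamma_{A})\big((A\tau+B)D^{-1}\big).\]
Let $\det A=p^{j}$. The Weil representation gives $F_{\varphi}|\gamma_{A}=\chi(p)^{j}F_{\varphi_{A}}$. A term with exponent $T'$ acquires the exponent $T={}^{t}\!AT'A/p$. The sum over $B$ multiplies it by $p^{(r-j)(r-j+1)/2}$ if $T$ is $p$-integral, and by 0 otherwise. As
\[r^{2}-\frac{r(r+1)}{2}-r(r-j)+\frac{(r-j)(r-j+1)}{2}=\frac{j(j-1)}{2}\]
and $\chi(p)=-1$, the total factor is $\mu(A)$.

$(ii)$ This is classical (compare \cite{An}). By $(i)$ and Equation \eqref{mobius}, the $T$th coefficient is a sum over the $x\in M_{S}^{r}$ which are independent modulo $p$ and satisfy $p^{-1}Q(x)=pT$. There are no such $x$, by Equation \eqref{nonsplit} for $(M_{S},Q/p)$.

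$(iii)$ This is due to Evdokimov \cite{Ev}, and we recall the reason. View holomorphic forms of fixed weight and level as adelic forms on $GSp_{2r}$. The spherical Hecke algebra at $p$ is commutative, and it acts semi-simply on the cusp forms because of the Petersson product. The forms orthogonal to the cusp forms give a stable complement. The Siegel operators at all the cusps embed this complement into finitely many spaces of holomorphic forms on $GL_{1}\times GSp_{2r-2}$. There the Hecke algebra acts through that of this Levi subgroup, and induction on the genus applies. This proves the lemma.
\end{proof}

The last proof of this Section uses Fourier--Jacobi coefficients in the manner of \cite{BD}.

\begin{proof}[Proof of Lemma \ref{unimod}]
Suppose that such a form $F=\sum_{T}a(T)\mathbf{e}(T\tau)$ is non-zero. Let $j<r$ be the maximal rank modulo $p$ of a matrix $T$ with $a(T)\neq0$. A symmetric matrix of rank $j$ has an invertible principal minor of size $j$. After permuting the coordinates, we may therefore assume that the upper left $j\times j$ block $T_{1}$ of one such $T$ is invertible over $\Z_{p}$.

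The Fourier--Jacobi coefficient of $F$ of index $T_{1}$ is non-zero. Let $h$ be a non-zero component of its theta decomposition (for $j=0$ take $h=F$). It is a holomorphic Siegel modular form of genus $g=r-j$ and weight $w=r-\frac{j}{2}>0$, with a unitary multiplier, on some $\Gamma(N')$ with $p\nmid N'$. Its exponents are the Schur complements of $T_{1}$ in matrices $T$ with $a(T)\neq0$. They all vanish modulo $p$, by the maximality of $j$.

After enlarging $N'$ by a factor prime to $p$, the function $|h|(\det\Im\tau)^{w/2}$ is thus invariant under $\Gamma(N')$ and under the translation of $\tau_{11}$ by $N'/p$. The group they generate contains an element of trace $2g+N'^{2}/p$. No positive power of this element is integral, so that the group contains the lattice $\Gamma(N')$ with infinite index and is not discrete. The Lie algebra of its closure is a non-zero ideal, since $\Gamma(N')$ is Zariski dense. Hence the group is dense in $Sp_{2g}(\mathbb{R})$, and our function is a non-zero constant. This makes $\log\det\Im\tau$ pluriharmonic, which is false. This proves the lemma.
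\end{proof}

\section{Intersections and Galois Representations---Proofs \label{ProofsS}}

\begin{proof}[Proof of Proposition \ref{inter}]
We keep the notation of Section \ref{ProofsT}, and compute on the special fiber of the Rapoport--Zink space. There $S$ is represented by one component $D_{M}^{+}$ of some $D_{M}$, and $S_{f}$ pulls back to $\sum_{M'}f(M')D_{M'}$, the data away from $p$ being fixed.

The subspace $I_{M}$ of $E$ is isotropic of dimension $d$, so that $I_{M}^{\perp}=I_{M}$. By Equation \eqref{tangent}, the locus of $M$ in the special fiber is therefore the smooth variety $D_{M}$, with tangent bundle $\omega^{-1}\otimes I_{M}$.

If $D_{M}$ meets $D_{M'}$ then $(M,M')\subseteq\Z_{p}$, which means $pM'\subseteq M$. The image $J$ of $pM'$ in $\Omega$ is isotropic, of some dimension $0\leq j\leq d$, and we call $M'$ a \emph{$j$-neighbor} of $M$. The intersection consists of the points with $J\subseteq\cL$. As a set, it is thus the variety of the same type for $J^{\perp}/J$, of dimension $i=d-j$. The pairing between $M/pM$ and $M'/pM'$ has rank $j$. Hence $I_{M}\cap I_{M'}=I_{M}\cap I_{M'}^{\perp}$ is the kernel of a surjection from $I_{M}$ to a trivial bundle of rank $j$. The tangent spaces of the intersection therefore have dimension $i$, and it is smooth. Its excess bundle is
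\[\omega^{-1}\otimes E/(I_{M}+I_{M'})\cong\omega^{-1}\otimes(I_{M}\cap I_{M'})^{\vee}.\]
By Equation \eqref{bundles} this has the Chern classes of $(\cL/\cN)^{-1}\otimes(\cN/J)$. It follows that
\[D_{M}^{+}\cdot D_{M'}=e_{i}(p):=\int_{D_{i}^{+}}c_{i}\big((\cL/\cN)^{-1}\otimes\cN\big),\]
where $D_{i}^{+}$, with its own bundles $\cL$ and $\cN$, is one component of the variety attached to a non-split space of dimension $2i+2$. The two components are interchanged by a reflection, and $e_{0}=1$.

We claim that $e_{i}(p)$ is a polynomial in $p$. Let $\mathcal{F}$ be the variety of isotropic subspaces $\cN$ of dimension $i$ in that space. It has smooth maps $\pi^{\pm}$ to the two families of Lagrangians, and $D_{i}^{+}$ is the inverse image of the diagonal under $(\Fr\circ\pi^{+},\pi^{-})$. This inverse image is transversal, since $\Fr$ has zero differential. On classes of codimension $c$, the pull-back by $\Fr$ is $p^{c}$ times the pull-back by a reflection. The K\"{u}nneth decomposition of the diagonal now writes $e_{i}(p)$ as $\sum_{c}n_{c}p^{c}$, where the $n_{c}$ come from the Schubert calculus of $\mathcal{F}$ and do not depend on $p$. For instance, $e_{1}(p)=-2p$.

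Let $T_{j}$ be the Hecke operator which sums over the $j$-neighbors. We have shown that
\[S\cdot S_{f}=\sum_{j=0}^{d}e_{d-j}(p)(T_{j}f)(h_{S}).\]
By Macdonald's formula, the Satake transform of $T_{j}$ is a universal Laurent polynomial in $p$ and the $\alpha_{i}$, invariant under the Weyl group. Its highest term is $\alpha_{1}\cdots\alpha_{j}$ times a power of $p$. The monomial $\alpha_{1}\cdots\alpha_{d}$ thus appears only for $j=d$, where $e_{0}=1$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{isot}]
Let $\mathbf{G}$ be the Zariski closure of the image of $\Gamma_{\Q}$ in $O_{2r}\times GL(B)$. The assumed identity holds on all of $\mathbf{G}$. Hence the weights of a maximal torus $\mathbf{T}$ on $B$ are among those of $\rho$. The latter form a single Weyl orbit, so that every composition factor of $B$ under the identity component $\mathbf{G}^{0}$ is $\rho$.

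The Lie algebra of the unipotent radical of $\mathbf{G}^{0}$ embeds into $\mathrm{End}(B)$. Its composition factors thus occur in $\rho\otimes\rho^{\vee}$, and each of them has a zero weight. If the radical is non-trivial, it therefore contains an element $u\neq1$ commuting with $\mathbf{T}$. For general $t\in\mathbf{T}$ the matrix $\rho(tu)=\rho(t)$ has distinct eigenvalues, while $tu$ is not semi-simple on $B$. This contradicts the assumption. Hence $\mathbf{G}^{0}$ is reductive, and $B=\rho\otimes B'$ for a representation $B'$ of the finite group $\mathbf{G}/\mathbf{G}^{0}$.

Let $\beta$ be an eigenvalue on $B'$ of some component of $\mathbf{G}$. That component maps onto a component of $O_{2r}$, and multiplication by $\beta$ must preserve the set of eigenvalues of each element of the latter. As $r\geq2$, a general element shows that $\beta=1$. Thus $B'$ is trivial, which proves the lemma.
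\end{proof}

\end{document}
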